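\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Bd}{\mathcal{B}}
\newcommand{\pt}{\mathbin{\widehat{\otimes}}}
\newcommand{\dg}{\operatorname{dg}}
\newcommand{\db}{\operatorname{db}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The global homological dimension of C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the global dimension and the bidimension, in the category of Banach
modules, of every separable C*-algebra. Both equal $0$ if the algebra is finite
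dimensional. Both equal $2$ if it is infinite dimensional and has a finite
composition series whose factors are $c_0$-sums of matrix algebras. Both are
infinite in all other cases, and this last assertion does not need
separability. In particular, $C[0,1]$, $K(\ell^2)$ and $B(\ell^2)$ have
infinite global dimension, and no C*-algebra has global dimension one. This
answers questions of A.~Ya.~Helemskii. The proofs test cochains against
essential ideals and their approximate identities.
\end{abstract}

\maketitle

\section{Introduction.}
Let $A$ be a C*-algebra. Its {\em global dimension} $\dg A$ is the supremum of
the projective dimensions of the Banach left $A$-modules. Its {\em bidimension}
$\db A$ is the degree above which the continuous Hochschild cohomology of $A$
vanishes for all Banach bimodules. One always has $\dg A\le \db A$. Our aim is
to compute these two numbers.

A.~Ya.~Helemskii \cite{He1} proved in 1972 that the global dimension of an
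infinite dimensional Banach function algebra is at least $2$. The same bound
was obtained by Z.~A.~Lykova \cite{L} for infinite dimensional CCR-algebras,
and by O.~Yu.~Aristov \cite{A} for separable C*-algebras that are non-unital,
or are infinite dimensional and of type I. The value $2$ is attained by $c_0$,
and W.~Moran \cite{M} found a non-metrizable compact space $K$ with
$\dg C(K)=\infty$. Two problems of this theory (see \cite{He2}, \cite{He3})
have, to our knowledge, remained open. One is to find the dimensions of the
basic examples, such as $C[0,1]$ and the compact operators, for which we know
of no earlier lower bound better than $2$. The other is to decide whether
$\dg A\ge 2$ for every infinite dimensional C*-algebra.

We settle both problems. We show that $\dg A=\infty$ unless $A$ is obtained from
$c_0$-sums of matrix algebras by finitely many extensions. For separable
algebras of this exceptional kind, $\db A\le 2$. Thus the two dimensions agree
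on separable C*-algebras, and their only values are $0$, $2$ and $\infty$.

Our proof has a loose parallel in the work of M.~Kaneda and V.~I.~Paulsen \cite{KP}. They
regard an ideal and the algebra around it as modules. They show that a
two-sided ideal is essential exactly when it controls the module maps on the
algebra, and exactly when multiplying by its approximate identity recovers all
norms \cite[Corollary 5.4]{KP}. Essential ideals
appear twice in our proof. First, our test module is the essential extension
$\ell^\infty(\Lambda,A)$ of the ideal $c_0(\Lambda,A)$. Cochains are not module
maps, but for large $\Lambda$ we find a vector at which they are still
controlled by the ideal. Second, we measure a tensor by inserting between its
factors finite rank projections. These serve as an approximate identity for the
essential ideal of compact operators in a representation.

Several other ingredients are classical. The failure of $c_0$ to be
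complemented in $\ell^\infty$ is already central in \cite{He1}, and our count of
almost disjoint sets follows R.~Whitley's proof of that fact \cite{W}. Averaging
compact operators to zero goes back to B.~E.~Johnson and S.~K.~Parrott
\cite{JP}. The exchange of two indices in Section \ref{main} is a finite form of
Grothendieck's double limit argument. The upper bound is routine, and in the
commutative case it is not new; see \cite{T}.

We write $A^1$ for $A$ if $A$ is unital, and for its unitization otherwise. The
dimensions of $A$ and $A^1$ are the same \cite{He2}, so we work with unital
algebras and unital Banach modules.

\section{Definitions.}
The lower bound uses little of the C*-structure. So let $B$ be a unital Banach
$*$-algebra with isometric involution and $\|1\|=1$. By a {\em unitary} we mean
an element $g$ with $g^*g=gg^*=1$ and $\|g\|=1$. The symbol $\pt$ denotes the
projective tensor product, and $\E$ denotes the mean over a finite set. An
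integer $k\ge 2$ is fixed, except where we say otherwise.

\begin{definition}\label{def}
(1) $H^n(B,M)$ is the cohomology of the bounded multilinear maps from $B$ to a
bimodule $M$, with the Hochschild coboundary $\delta$. For left modules $X,Y$,
the space $\Bd(X,Y)$ of bounded linear maps is a bimodule under
$(aTa')(x)=aT(a'x)$. The number $\db B$ is the least $n$ such that $H^m(B,M)=0$
for all $m>n$ and all $M$. The number $\dg B$ is defined in the same way, using
only the bimodules $\Bd(X,Y)$.

(2) For a left module $X$, let $\Omega X$ be the closed submodule of
$B^{\pt k}\pt X$ annihilated by $m_1,\dots,m_k$, where $m_j$ replaces the $j$th
tensor sign by a product. Write $\Omega$ for the bimodule $\Omega B$. We
multiply tensors by joining their ends:
$(\cdots\otimes a)(b\otimes\cdots)=\cdots\otimes ab\otimes\cdots$. Put
$da=1\otimes a-a\otimes 1$ and
$$c(a_1,\dots,a_k)=da_1\cdots da_k\in\Omega .$$
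Let $c_X(a_1,\dots,a_k)\in\Bd(X,\Omega X)$ be the map
$x\mapsto c(a_1,\dots,a_k)x$.

(3) The {\em homogeneous form} of an $n$-cochain $f$ is the function of $n+1$
unitaries
$$\tilde f(g_0,\dots,g_n)=g_0\,f(g_0^*g_1,\dots,g_{n-1}^*g_n)\,g_n^*.$$

(4) Let $\Gamma$ be a countable group of unitaries. A {\em tame primitive} on
$\Gamma$ is a bounded function $\beta:\Gamma^k\times\Gamma\to\Omega$ with the
following properties.
\begin{itemize}
\item[(P1)] $\sum_{j=0}^k(-1)^j\beta(g_0,\dots,\widehat{g_j},\dots,g_k;v)
=\tilde c(g_0,\dots,g_k)$.
\item[(P2)] $\beta(ug_1,\dots,ug_k;uv)=u\,\beta(g_1,\dots,g_k;v)\,u^*$ for
$u\in\Gamma$.
\item[(P3)] For each $g\in\Gamma^k$ and $\eps>0$ there is a finite dimensional
subspace $D\subset B$ such that
$\operatorname{dist}(\beta(g;v),D^{\otimes k}\otimes B)<\eps$ for all
$v\in\Gamma$.
\end{itemize}

(5) For a state $\omega$ and a nonempty finite set $\Phi$ of unitaries, put
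$$\sigma(\omega,\Phi)=\E_{g,h\in\Phi}|\omega(gh^*)|^2.$$
A {\em spreading family of length $L$} consists of nonempty finite sets of
unitaries $\Phi_t$, indexed by the tuples $t=(N_1,\dots,N_l)$ of positive
integers with $1\le l\le L$, and of states $\omega_t$, indexed by the tuples of
length $L$. Writing $t|l$ for the initial segment of length $l$, we require for
every $t=(N_1,\dots,N_L)$ and $l\le L$ that
\begin{itemize}
\item[(S1)] $|u\Phi_{t|l}\,\triangle\,\Phi_{t|l}|\le|\Phi_{t|l}|/N_l$ whenever
$u\in\Phi_{t|i}$ and $i<l$,
\item[(S2)] $\sigma(\omega_t,\Phi_{t|l})\le 1/N_l$.
\end{itemize}
We call $B$ {\em spreading} if it has spreading families of every length.

(6) A C*-algebra $A$ is {\em layered} if it has closed ideals
$0=I_0\subset\dots\subset I_n=A$ such that each $I_j/I_{j-1}$ is a $c_0$-sum of
full matrix algebras.
\end{definition}

\begin{remark}\label{rem}
(1) The space $H^n(B,\Bd(X,Y))$ is $\operatorname{Ext}^n_B(X,Y)$, and $\db B$ is
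the projective dimension of the bimodule $B$. So our definitions agree with the
usual ones. For these facts, and for the homological algebra of admissible
(that is, linearly split) complexes, see \cite[Chapter III]{He2}.

(2) Since $d$ is a derivation, its cup power $c$ is a bounded $k$-cocycle. So is
$c_X$, which is the image of $c$ under a bimodule map.

(3) Direct substitution gives
$$\widetilde{\delta f}(g_0,\dots,g_{n+1})
=\sum_{j}(-1)^j\tilde f(g_0,\dots,\widehat{g_j},\dots,g_{n+1})$$
and $\tilde f(ug_0,\dots,ug_n)=u\tilde f(g_0,\dots,g_n)u^*$. Also
\begin{equation}\label{ctilde}
\tilde c(g_0,\dots,g_k)=\prod_{j=1}^k
\bigl(g_{j-1}\otimes g_{j-1}^*-g_j\otimes g_j^*\bigr).
\end{equation}

(4) $A$ is layered if and only if $A^1$ is. Every irreducible representation of
a layered algebra is finite dimensional.
\end{remark}

\section{Cochains on an essential extension.}
In this section we reduce the problem on left modules to one on functions with
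values in $\Omega$. We need A.~Hajnal's free set theorem \cite{Ha}. Let
$\mu<\nu$ be infinite cardinals, and assign to each point $\lambda$ of a set of
size $\nu$ a subset $N(\lambda)$ of size less than $\mu$. Then some subset of
size $\nu$ is {\em free}, meaning that $\lambda'\notin N(\lambda)$ for any two
distinct points $\lambda,\lambda'$ of it.

\begin{theorem}\label{tame}
There is a set $\Lambda$ for which the left module $X=\ell^\infty(\Lambda,B)$
has the following property. If $c_X$ is a coboundary, then every countable group
of unitaries in $B$ carries a tame primitive.
\end{theorem}

\begin{proof}
Let $W=B^{\pt(k+1)}$, and let $\kappa$ be an infinite cardinal that is at least
$|W|^{\aleph_0}$ and at least $|W^*|$. Choose a cardinal $\theta>\kappa^+$ of
countable cofinality. By K\"onig's theorem, $\theta^{\aleph_0}>\theta$. Let
$\Lambda$ have size $\theta^+$.

Let $\iota_\lambda:B\to X$ be the inclusion of the $\lambda$th coordinate. Let
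$Q_\lambda:B^{\pt k}\pt X\to W$ evaluate the last factor at $\lambda$. These are
contractive module maps, and $Q_\lambda$ carries $\Omega X$ into $\Omega$.

Suppose that $c_X=\delta b$, and let $\Gamma=\{v_1,v_2,\dots\}$ be a countable
group of unitaries. For $g\in\Gamma^k$ put $T_g=\tilde b(g)\in\Bd(X,\Omega X)$,
and define
$$\beta_\lambda(g;v)=(Q_\lambda T_g\iota_\lambda v)\,v^*.$$
By Remark \ref{rem} (3), each $\beta_\lambda$ satisfies (P1) and (P2), and it is
bounded by $\|b\|$. There are at most $\kappa$ possibilities for
$\beta_\lambda$. Hence $\beta_\lambda$ equals a fixed function $\beta$ for all
$\lambda$ in a set $\Lambda_0$ of size $\theta^+$. We show that $\beta$
satisfies (P3).

For $\lambda\in\Lambda_0$, let $N(\lambda)$ consist of the
$\lambda'\in\Lambda_0\setminus\{\lambda\}$ such that
$Q_\lambda T_g\iota_{\lambda'}v\ne 0$ for some $g$ and $v$. For fixed $g$, $v$
and $f\in W^*$, the numbers $f(Q_\lambda T_g\iota_{\lambda'}v)$ are absolutely
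summable in $\lambda'$. Thus $|N(\lambda)|\le\kappa$, and $\Lambda_0$ has a free
subset of size $\theta^+$.

Let $\mathcal T$ be the tree of nonempty finite sequences in $\theta$. Choose
distinct points $\lambda_t$, $t\in\mathcal T$, in the free subset. For
$S\subset\mathcal T$, let $x_S\in X$ have the value $v_{|t|}$ at $\lambda_t$ for
$t\in S$, and the value $0$ elsewhere. Given $g\in\Gamma^k$, $t\in\mathcal T$
and $f\in W^*$, consider
$$\nu(S)=f\bigl(Q_{\lambda_t}T_g\,x_{S\setminus\{t\}}\bigr).$$
This is a finitely additive measure of bounded variation on $\mathcal T$. By
freeness it vanishes on finite sets. Distinct branches of $\mathcal T$ have
finite intersection, so $\nu$ is nonzero on only countably many branches. There
are at most $\theta$ such measures and there are $\theta^{\aleph_0}$ branches.
Therefore all the measures vanish on some branch $S=\{t_1,t_2,\dots\}$, where
$|t_j|=j$. This says that
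$$Q_{\lambda_{t_j}}T_g\,x_S=Q_{\lambda_{t_j}}T_g\,\iota_{\lambda_{t_j}}v_j
=\beta(g;v_j)\,v_j\qquad\text{for all $g$ and $j$.}$$

Now fix $g$ and $\eps$. The single tensor $T_gx_S$ lies within $\eps$ of
$D^{\otimes k}\otimes X$ for some finite dimensional $D\subset B$. Applying
$Q_{\lambda_{t_j}}$ and multiplying on the right by $v_j^*$ gives (P3).
\end{proof}

\section{Spreading algebras.}
Next we show that almost every C*-algebra is spreading.

\begin{lemma}\label{folner}
Let $(\Psi_m)$ be a left F{\o}lner sequence in a group of unitaries of $B$. If
$\sigma(\omega,\Psi_m)\to 0$ for some state $\omega$, then $B$ is spreading.
\end{lemma}

\begin{proof}
Take $\omega_t=\omega$. By recursion on the length of $t$, take $\Phi_t=\Psi_m$
with $m$ so large that (S1) and (S2) hold.
\end{proof}

\begin{lemma}\label{lift}
Let $B$ be a unital C*-algebra whose self-adjoint elements have countable
spectrum. Let $\pi$ be a $*$-homomorphism on $B$, and let $p,r\in B$ be
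projections. Then every partial isometry $e\in\pi(rBp)$ lifts to a partial
isometry in $rBp$. In particular, every projection in $\pi(pBp)$ lifts to a
projection below $p$.
\end{lemma}

\begin{proof}
Let $x\in rBp$ lift $e$, and choose $\tau\in(0,1)$ outside the spectrum of
$x^*x$. Put $f(\lambda)=\lambda^{-1/2}$ for $\lambda>\tau$ and $f(\lambda)=0$
otherwise. Then $v=xf(x^*x)$ is the required partial isometry. If $e$ is a
projection, use $v^*v$.
\end{proof}

\begin{proposition}\label{spread}
A unital C*-algebra $B$ is spreading in each of the following cases:
\begin{itemize}
\item[(i)] some self-adjoint element has uncountable spectrum,
\item[(ii)] some irreducible representation is infinite dimensional,
\item[(iii)] $B$ is not layered.
\end{itemize}
\end{proposition}

\begin{proof}
(i): There is a unitary $u$ with uncountable spectrum. Choose a probability
measure $\nu$ without atoms on this spectrum, and extend it to a state $\omega$
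of $B$. For $\Psi_m=\{u^n:0\le n<m\}$ we have
$$\sigma(\omega,\Psi_m)=\iint\Bigl|\frac1m\sum_{n<m}(z\bar w)^n\Bigr|^2
d\nu(z)\,d\nu(w).$$
This tends to the $\nu\times\nu$-measure of the diagonal, which is $0$. So Lemma
\ref{folner} applies.

For the rest of the proof we may assume that all self-adjoint elements of $B$
have countable spectrum. This property passes to quotients and corners.

(ii): Let $\pi$ be an irreducible representation on an infinite dimensional
space. Call a nonzero projection $p$ in an algebra $C$ minimal if $pCp=\C p$. In
$\pi(B)$, any nonzero projection that is not minimal is a sum of two nonzero
projections. If there were no minimal ones, repeated splitting would produce a
copy of $C(2^{\N})$, which has elements with uncountable spectrum. So $\pi(B)$
has a minimal projection. By irreducibility it has rank one, and $\pi(B)$
contains the compact operators.

Let $\xi_0,\xi_1,\dots$ be orthonormal, with matrix units $e_{ij}$. Lift
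$e_{00}$ to a projection $v_0=p_0$. Using Lemma \ref{lift} inductively, lift
$e_{n0}$ to a partial isometry
$$v_n\in\Bigl(1-\sum_{j<n}v_jv_j^*\Bigr)Bp_{n-1},$$
and put $p_n=v_n^*v_n\le p_{n-1}$. Then
$u_n=v_n+v_n^*+1-p_n-v_nv_n^*$ is unitary. The operator $\pi(u_n)$ exchanges
$\xi_0$ and $\xi_n$ and fixes the other $\xi_j$.

The group $\Psi_n$ generated by $u_1,\dots,u_n$ is finite. To see this, put
$q_m=p_m-p_{m+1}$ for $m<n$ and $q_n=p_n$. For $0\le m\le n$, the elements
$v_iq_mv_j^*$ with $0\le i,j\le m$ form mutually orthogonal systems of matrix
units. Each of $u_1,\dots,u_n$ is a permutation matrix in each system, and is
the identity on the complement.

The increasing sequence $(\Psi_n)$ is a F{\o}lner sequence for its union, and
$\Psi_n$ permutes $\xi_0,\dots,\xi_n$ transitively. For
$\omega=\langle\pi(\cdot)\xi_0,\xi_0\rangle$ we get
$\sigma(\omega,\Psi_n)=1/(n+1)$. Again Lemma \ref{folner} applies.

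(iii): We may now also assume that all irreducible representations are finite
dimensional. In any C*-algebra, the closed linear span of the minimal
projections is an ideal, and it is a $c_0$-sum of algebras of compact operators
(see \cite{GK}). Put $I_0=0$, and let $I_{n+1}/I_n$ be this ideal in $B/I_n$.
Each $I_{n+1}/I_n$ is then a $c_0$-sum of matrix algebras. Since $B$ is not
layered, $1\notin I_n$ for every $n$.

Suppose that $n\ge 1$ and that $p\notin I_n$ is a projection. The corner of
$B/I_{n-1}$ given by $p$ is infinite dimensional, since otherwise the image of
$p$ would be a finite sum of minimal projections. So this corner has a
self-adjoint element with countably infinite spectrum, and hence an infinite
orthogonal sequence of nonzero projections. Lifting them one at a time, we find
an infinite orthogonal sequence of projections below $p$, none of them in
$I_{n-1}$.

Fix $L$. Starting from $p_\emptyset=1$, we obtain projections
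$p_r\notin I_{L-|r|}$, indexed by the tuples $r$ of positive integers with
$|r|\le L$. For $|r|<L$, the projections $p_{(r,1)},p_{(r,2)},\dots$ are
orthogonal and lie below $p_r$. For $|r|=L$ choose a state $\varphi_r$ with
$\varphi_r(p_r)=1$.

Given $t=(N_1,\dots,N_l)$, let $C_t$ be the finite dimensional commutative
algebra generated by the $p_r$ with $|r|\le l$ and $r_j\le N_j$ for all $j$. Let
$\Phi_t$ be its group of self-adjoint unitaries. These groups increase as $t$ is
extended, so (S1) holds. For $|t|=L$, let $\omega_t$ be the mean of the
$\varphi_r$ with $r_j\le N_j$ for all $j$. It gives equal mass to
$N_1\cdots N_l$ minimal projections of $C_{t|l}$, and mass $0$ to the others.
Averaging over signs gives
$\sigma(\omega_t,\Phi_{t|l})=1/(N_1\cdots N_l)$, which proves (S2).
\end{proof}

\section{Main results.}\label{main}
We first prove the lower bound, again for a Banach $*$-algebra $B$ as in Section
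2. We then compare the various finiteness conditions for C*-algebras.

\begin{theorem}\label{infinite}
If $B$ is spreading, then for every $k\ge 2$ there is a left module $X$ such
that $c_X$ is not a coboundary. Consequently $\dg B=\db B=\infty$.
\end{theorem}

\begin{proof}
Let $X$ be as in Theorem \ref{tame}, and suppose that $c_X$ is a coboundary. Fix
a spreading family of each length, and let $\Gamma$ be the countable group
generated by all the sets in these families. Let $\beta$ be a tame primitive on
$\Gamma$, bounded by $K\ge 1$. Choose $\eps\in(0,1)$ with
\begin{equation}\label{eps}
(5k+2)\,k!\,K\sqrt\eps<1,
\end{equation}
and an integer $M\ge\eps^{-2}$. Partition the disc $\{|z|\le k!K\}$ into
finitely many cells of diameter at most $\eps$. By Ramsey's theorem there is an
$L$ with the following property. Whenever the $(2k+1)$-element subsets of
$\{1,\dots,L\}$ are colored by $(k-1)$-tuples of cells, there is a homogeneous
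set with $2M+2k-1$ elements. We use the spreading family of length $L$.

\smallskip
{\em Step 1: The projections.}
Put $E_0=\C 1$. For $l=1,\dots,L$ we choose in turn finite dimensional subspaces
$D_l,E_l\subset B$ and an integer $N_l$, and we write
$\Phi_l=\Phi_{(N_1,\dots,N_l)}$. By (P3), choose $D_l$ so that
\begin{equation}\label{D}
\operatorname{dist}\bigl(\beta(g;v),D_l^{\otimes k}\otimes B\bigr)<\eps
\quad\text{for }g\in(\Phi_1\cup\dots\cup\Phi_{l-1})^k,\ v\in\Gamma.
\end{equation}
Let $E_l$ be the span of $E_{l-1}$, $D_l^*E_{l-1}$ and
$\Phi_1^*\cup\dots\cup\Phi_{l-1}^*$. Then take $N_l\ge\eps^{-2}\dim E_l$.

Let $\omega=\omega_{(N_1,\dots,N_L)}$, and let $B$ act on its GNS space with
cyclic unit vector $\xi$. This representation is contractive. Let $P_l$ be the
projection onto $E_l\xi$, so that $P_1\le\dots\le P_L$. Let $\rho_l$ be the mean,
over $g\in\Phi_l$, of the rank one projections onto $g^*\xi$. With
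$\|\cdot\|_2$ denoting the Hilbert--Schmidt norm, (S2) gives
$\|\rho_l\|_2^2=\sigma(\omega,\Phi_l)\le 1/N_l$. Hence
\begin{equation}\label{HS}
\|P_s\|_2\,\|\rho_i\|_2\le\eps\qquad(s\le i).
\end{equation}

\smallskip
{\em Step 2: The functionals.}
For $r=(r_1,\dots,r_k)\in\{1,\dots,L\}^k$, define a contractive bimodule map
$\Theta_r$ on $B^{\pt(k+1)}$ and a functional $F_r$ by
$$\Theta_r(x_0\otimes\dots\otimes x_k)=x_0P_{r_1}x_1\cdots P_{r_k}x_k,\qquad
F_r(w)=\langle\Theta_r(w)\xi,\xi\rangle .$$
Consider a {\em chain}, by which we mean indices
$$1\le i_0<s_1<i_1<s_2<\dots<s_k<i_k\le L .$$
For a permutation $\tau$ of $\{1,\dots,k\}$ write
$s_\tau=(s_{\tau(1)},\dots,s_{\tau(k)})$, and put
$$G=\sum_\tau\operatorname{sgn}(\tau)F_{s_\tau}.$$
Let $g_j\in\Phi_{i_j}$ and $v\in\Phi_L$ be independent and uniformly
distributed, and put
$$z=\E\,\tilde c(g_0,\dots,g_k),\qquad
w_j=\E\,\beta(g_0,\dots,\widehat{g_j},\dots,g_k;v).$$
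Then $w_j\in\Omega$ and $\|w_j\|\le K$. Moreover $w_j$ depends only on the
indices $i_m$ with $m\ne j$. By (P1),
\begin{equation}\label{sum}
G(z)=\sum_{j=0}^k(-1)^jG(w_j).
\end{equation}
We shall find a chain for which the left side is close to $1$ and every term on
the right is small.

\smallskip
{\em Step 3: For every chain, $|G(z)-1|\le 2k\,k!\sqrt\eps$.}
If $i<s$ and $g\in\Phi_i$, then $g^*\in E_s$, so $gP_sg^*\xi=\xi$. If $i>s$,
then by (\ref{HS})
$$\E_{g\in\Phi_i}\|gP_sg^*\xi\|^2=\Tr(P_s\rho_i)\le\eps .$$
Fix $\tau$. By (\ref{ctilde}),
$\Theta_{s_\tau}(\tilde c(g_0,\dots,g_k))=R_1\cdots R_k$, where
$$R_j=g_{j-1}P_{s_{\tau(j)}}g_{j-1}^*-g_jP_{s_{\tau(j)}}g_j^* .$$
Each $R_j$ is a difference of two projections, hence a contraction. Put $e_j=1$
if $\tau(j)=j$, and $e_j=0$ otherwise. Since $i_{j-1}<s_{\tau(j)}<i_j$ exactly
when $\tau(j)=j$, the two facts above give
$\E\|R_j\xi-e_j\xi\|\le 2\sqrt\eps$. By telescoping,
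$$\|R_1\cdots R_k\xi-e_1\cdots e_k\xi\|\le\sum_j\|R_j\xi-e_j\xi\| .$$
So $F_{s_\tau}(z)$ is within $2k\sqrt\eps$ of $1$ if $\tau$ is the identity, and
within $2k\sqrt\eps$ of $0$ otherwise. Now sum over $\tau$.

\smallskip
{\em Step 4: For every chain, $|G(w_0)|\le(k+2)\,k!\,K\eps$.}
The $k+1$ variables in $w_0$ range over sets $\Phi_l$ with $l>s_1$. By (P2) and
(S1),
$$\|uw_0u^*-w_0\|\le(k+1)K\eps\qquad(u\in\Phi_{s_1}).$$
One of the inserted projections is $P_{s_1}$. By the definition of the
projective norm, $\|\Theta_{s_\tau}(w_0)\|_2\le K\|P_{s_1}\|_2$. So by
(\ref{HS}),
$$\bigl|\E_{u\in\Phi_{s_1}}F_{s_\tau}(uw_0u^*)\bigr|
=\bigl|\Tr\bigl(\Theta_{s_\tau}(w_0)\rho_{s_1}\bigr)\bigr|\le K\eps .$$
Thus $|F_{s_\tau}(w_0)|\le(k+2)K\eps$ for each $\tau$.

\smallskip
{\em Step 5: For every chain, $|G(w_k)|\le 2\,k!\,\eps$.}
Write $s=s_k$. Since $i_0,\dots,i_{k-1}<s$, by (\ref{D}) there is
$w'\in D_s^{\otimes k}\otimes B$ with $\|w_k-w'\|<\eps$. Fix $\tau$, and let
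$\tau(l)=k$. Let $F'$ be the functional obtained from $F_{s_\tau}$ by replacing
$P_s$, which occupies the $l$th place, by $1$. It is contractive and factors
through $m_l$, so $F'(w_k)=0$.

If $x_0,\dots,x_{l-1}\in D_s$, then the vector
$$x_{l-1}^*P_{s_{\tau(l-1)}}\cdots x_1^*P_{s_{\tau(1)}}x_0^*\xi$$
lies in the span of $D_s^*E_{s-1}\xi$, and so it is fixed by $P_s$. Hence
$F_{s_\tau}(w')=F'(w')$. It follows that $|F_{s_\tau}(w_k)|\le 2\eps$.

\smallskip
{\em Step 6: For some chain, $|G(w_j)|\le 2\,k!\,K\eps$ for all $0<j<k$.}
Color each chain by the cells that contain $G(w_1),\dots,G(w_{k-1})$. Let $H$ be
a homogeneous set with $2M+2k-1$ elements.

Fix $j$ with $0<j<k$. Use the first $2j-1$ elements of $H$ as
$i_0,s_1,\dots,i_{j-1}$, and the last $2(k-j)-1$ elements as
$i_{j+1},s_{j+2},\dots,i_k$. Let $n_0<\dots<n_{2M}$ be the remaining elements.
For $0\le q<M$, complete the chain by taking
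$$(s_j,i_j,s_{j+1})=(n_{2q},n_{2q+1},n_{2q+2}),$$
and call the resulting functional $G_q$. The tensor $w_j$ is the same for all
$q$. Write $S_q=P_{n_{2q}}$ and $\Delta_q=S_{q+1}-S_q$. The $\Delta_q$ are
mutually orthogonal projections.

Group the $k!$ terms of $G_q$ into pairs that differ by exchanging $s_j$ and
$s_{j+1}$. The two terms in a pair have opposite signs. On an elementary tensor
$x_0\otimes\dots\otimes x_k$, a pair takes, up to sign, the value
$$\langle VS_{q+1}\zeta,S_q\eta\rangle-\langle VS_q\zeta,S_{q+1}\eta\rangle
=\langle V\Delta_q\zeta,S_q\eta\rangle-\langle VS_q\zeta,\Delta_q\eta\rangle .$$
Here the operator $V$ and the vectors $\zeta,\eta$ do not depend on $q$, and
$\|V\|\|\zeta\|\|\eta\|\le\prod_m\|x_m\|$. By the Cauchy--Schwarz inequality,
$\sum_q\|\Delta_q\zeta\|\le\sqrt M\|\zeta\|$, and likewise for $\eta$. So the
absolute values, summed over $q$, total at most $2\sqrt M\prod_m\|x_m\|$.
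Passing to the projective tensor product and adding the $k!/2$ pairs, we get
$$\sum_{q<M}|G_q(w_j)|\le k!\,K\sqrt M .$$
Thus $|G_q(w_j)|\le k!K\eps$ for some $q$. By homogeneity,
$|G(w_j)|\le k!K\eps+\eps$ for every chain in $H$. This holds for each $j$, so
any chain in $H$ will do.

\smallskip
For such a chain, (\ref{sum}) and Steps 3--6 give
$$1\le k!\bigl(2k\sqrt\eps+(k+2)K\eps+2\eps+2(k-1)K\eps\bigr)
\le(5k+2)\,k!\,K\sqrt\eps ,$$
which contradicts (\ref{eps}). Hence $H^k(B,\Bd(X,\Omega X))\ne 0$.
\end{proof}

\begin{theorem}\label{equiv}
For a C*-algebra $A$, consider the following statements:
\begin{itemize}
\item[(1)] $\db A\le 2$,
\item[(2)] $\dg A\le 2$,
\item[(3)] $\db A<\infty$,
\item[(4)] $\dg A<\infty$,
\item[(5)] $A^1$ is not spreading,
\item[(6)] $A$ is layered.
\end{itemize}
Each of {\rm (1)}, {\rm (2)}, {\rm (3)} implies {\rm (4)}, and
{\rm (4)}$\implies${\rm (5)}$\implies${\rm (6)}. If $A$ is separable, then all
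six statements are equivalent.
\end{theorem}

\begin{proof}
Since $\dg A\le\db A$, we have (1)$\implies$(2)$\implies$(4) and
(1)$\implies$(3)$\implies$(4).

(4)$\implies$(5): This is Theorem \ref{infinite}.

(5)$\implies$(6): This is Proposition \ref{spread} (iii).

(6)$\implies$(1), for separable $A$: Let $B=A^1$, with ideals
$0=I_0\subset\dots\subset I_n=B$ whose factors $C_j=I_j/I_{j-1}$ are $c_0$-sums
of matrix algebras. The $C_j$ are separable and nuclear. By the Choi--Effros
lifting theorem \cite{CE}, each sequence
\begin{equation}\label{ses}
0\longrightarrow I_{j-1}\longrightarrow I_j\longrightarrow C_j\longrightarrow 0
\end{equation}
has a contractive linear section, so it is admissible. By the long exact
sequence of $\operatorname{Ext}$, it suffices to show that each $B$-bimodule
$C_j$ has projective dimension at most $2$.

We recall why a closed ideal $I$ of $B$ is a projective left module. Let $e$ be
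a strictly positive contraction in $I$. Choose continuous functions
$\phi_m\ge 0$ on $(0,1]$, for $m\ge 0$, with $\sum_m\phi_m^2=1$ and with
$\phi_m$ supported in $[2^{-m-1},2^{-m+1}]$. Put $f_m=\phi_m(e)$. For a finite
set $S$ and $x\in I$, the tensor $\sum_{m\in S}xf_m\otimes f_m$ is the mean of
$xy\otimes y$ over the elements $y=\sum_{m\in S}\pm f_m$. These satisfy
$\|y\|\le\sqrt2$, and $\|xy\|\to 0$ as $\min S\to\infty$. So
$x\mapsto\sum_mxf_m\otimes f_m$ is a bounded module map $I\to B\pt I$ that
splits the product. In the same way, $I$ is a projective right module.

Thus (\ref{ses}) is a projective resolution of $C_j$ of length one, both as a
left module and as a right module. The tensor product of these two resolutions
shows that the bimodule $C_j\pt C_j$ has projective dimension at most $2$.

Finally, suppose that $x\in C_j$ is supported in finitely many summands. Put
$\gamma(x)=\int xu\otimes u^*\,du$, integrated over the unitary group of the sum
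of these summands. The terms that mix two summands vanish, so $\gamma(x)$ does
not depend on the finite set chosen. The map $\gamma$ is contractive, and it is
a $B$-bimodule map by invariance of Haar measure. It splits the product
$C_j\pt C_j\to C_j$. So $C_j$ is a retract of $C_j\pt C_j$, and its projective
dimension is at most $2$.
\end{proof}

For the layered algebras we take the lower bound from Lykova's theorem
\cite{L}, which states that every infinite dimensional CCR-algebra has global
dimension at least $2$.

\begin{corollary}\label{values}
Every infinite dimensional C*-algebra $A$ satisfies $\dg A\ge 2$. If $A$ is any
separable C*-algebra, then
$$\dg A=\db A=\begin{cases}
0&\text{if $A$ is finite dimensional,}\\
2&\text{if $A$ is infinite dimensional and layered,}\\
\infty&\text{if $A$ is not layered.}
\end{cases}$$
\end{corollary}

\begin{proof}
If $A$ is not layered, then $\dg A=\infty$ by Theorem \ref{equiv}. If $A$ is
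layered, then it is a CCR-algebra by Remark \ref{rem} (4), so Lykova's theorem
applies when $A$ is infinite dimensional. The upper bound in the separable case
is Theorem \ref{equiv} (1). A finite dimensional C*-algebra is a projective
bimodule over itself, by the map $\gamma$ above.
\end{proof}

\section{Examples and applications.}
The first example includes the unit interval.

\begin{example}
Let $K$ be an infinite compact metrizable space. The algebra $C(K)$ is layered
exactly when some derived set $K^{(n)}$ of finite order is empty. In that case
$\dg C(K)=\db C(K)=2$. In every other case both dimensions are infinite. This
covers every uncountable $K$, and also countable spaces such as the ordinal
$\omega^\omega+1$.

For $K=[0,1]$ the nontrivial class is explicit. Here $\Omega$ is the ideal of
$C[0,1]^{\pt(k+1)}$ consisting of the functions that vanish whenever two
consecutive variables agree, and
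$$c(f_1,\dots,f_k)(t_0,\dots,t_k)=\prod_{j=1}^k\bigl(f_j(t_j)-f_j(t_{j-1})\bigr).$$
A primitive of $c$ would give one of $c_X$. Hence $H^k(C[0,1],\Omega)\ne 0$ for
every $k\ge 2$, although $C[0,1]$ is amenable.
\end{example}

\begin{example}
By Proposition \ref{spread} (ii), $K(H)$ and $B(H)$ have infinite global
dimension for every infinite dimensional Hilbert space $H$. So does every
infinite dimensional simple C*-algebra, for instance the CAR algebra, the Cuntz
algebras and the reduced C*-algebras of nonabelian free groups. An infinite
dimensional von Neumann algebra contains $\ell^\infty$, so it has infinite
global dimension by Proposition \ref{spread} (i).
\end{example}

Theorem \ref{infinite} also applies outside the class of C*-algebras.

\begin{corollary}
If a discrete group $G$ has an infinite amenable subgroup, then
$\dg\ell^1(G)=\infty$. In particular, $\dg\ell^1(\mathbb Z)=\infty$.
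\end{corollary}

\begin{proof}
Choose a F{\o}lner sequence $(\Psi_m)$ in a countably infinite amenable
subgroup. For the canonical trace $\omega$ we have
$\sigma(\omega,\Psi_m)=1/|\Psi_m|\to 0$. Apply Lemma \ref{folner} and Theorem
\ref{infinite}.
\end{proof}

\section{Conclusions and questions.}
(1) The only C*-algebras whose dimensions are not determined here are the
non-separable layered ones. For them we have only the bound $\dg A\ge 2$. The
proof of the upper bound used separability to split (\ref{ses}) and to make
ideals projective. We do not know which values occur in this class, or whether
$\dg A=\db A$ always holds in it.

(2) The module in Theorem \ref{tame} is very large. For a separable algebra that
is not layered, the bimodule $\Omega$ is separable and already has nonzero
cohomology in degree $k$. We do not know when the global dimension can be
detected by separable left modules.

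(3) It is natural to ask for the corresponding dimensions in the categories of
operator modules and completely bounded maps used in \cite{KP}. The functionals
$F_r$ are bounded for the Haagerup norm. However, the Hilbert--Schmidt estimate
in Step 4 depends on the projective norm, so our proof does not cover that
setting.

\end{document}
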